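\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Bireg}{Bireg}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\vol}{vol}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cl}[1]{\langle #1\rangle}

\title{Approximation of $p$-adic diffeomorphisms\\ by Cremona transformations}
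\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the approximation theorem of Koll\'ar and Mangolte for the real
projective plane holds over a $p$-adic field $K$ if and only if the residue
field $\FF_q$ has at most three elements. More precisely, the closure of the
Cremona transformations which are biregular on $\PP^2(K)$ has index
$(q-1)/\gcd(2,q-1)$ in the group of analytic diffeomorphisms. It is cut out by
a reciprocity law for the Jacobian, which is valid on every rational surface.
For $\PP^n$, in any dimension $n\ge2$, we show that the closure is an open
normal subgroup of index dividing $q-1$.
\end{abstract}

\section{Introduction}

A \emph{birational permutation} of a smooth projective variety $X$ over a field
$K$ is a birational self-map which, together with its inverse, is defined at
every point of $X(K)$. These maps form a group $\Bireg(X)$, see \cite{Cantat}
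and \cite[Remark~6.3]{UZ}. A basic problem is to decide which transformations
of $X(K)$ they induce or approximate.

Over the reals, Koll\'ar and Mangolte~\cite{KM} proved that every
diffeomorphism of the real locus of a rational surface is a $C^\infty$ limit of
birational permutations. This followed transitivity results of Biswas and
Huisman~\cite{BH} and of Huisman and Mangolte~\cite{HM}. Over a finite field,
Cantat~\cite{Cantat} showed that all permutations of $\PP^2(\FF_q)$ occur when
$q$ is odd or equal to $2$. For the remaining $q$ there is a parity
obstruction, conjectured by Asgarli, Lai, Nakahara and Zimmermann~\cite{ALNZ}
and proved by Genevois, Lonjou and Urech~\cite{GLU}.

To our knowledge, the corresponding problem over a finite extension $K$ of
$\QQ_p$ has remained open. Birational permutations are plentiful there too. If
$d=\theta^2$ is a nonsquare in $K$ and $z=x+\theta y$, one has the twisting maps
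$$
z\longmapsto z\,\frac{1-\theta\varphi}{1+\theta\varphi},
$$
where $\varphi$ is a rational function of $x^2-dy^2$. Their real counterparts
are the main tool in \cite{BH,HM}.

In this paper we solve the $p$-adic problem for the plane. Let $k=\FF_q$ be the
residue field. Given an analytic diffeomorphism $f$ of $\PP^n(K)$, cut the space
into small balls and multiply together the leading digits of the Jacobian of $f$
on these balls. The result $\delta(f)\in k^*$ does not depend on the balls. We
prove that
$$
f\in\Diff(\PP^2(K))\ \text{ is a $C^\infty$ limit of birational permutations}
\iff \delta(f)=\pm1
$$
(Theorem~\ref{thm:plane}). Thus the analogue of the theorem of Koll\'ar and
Mangolte is true for the plane over $\QQ_2$ and $\QQ_3$, and false over every
other $\QQ_p$. For example, the diffeomorphism of $\PP^2(\QQ_5)$ which equals
$(x,y)\mapsto(2x,y)$ on $\ZZ_5^2$ and the identity elsewhere is not even a
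$C^1$ limit. The obstruction is present on all rational surfaces
(Theorem~\ref{thm:reciprocity}).

In every dimension $n\ge2$ we prove that the condition $\delta(f)=1$ is
sufficient (Theorem~\ref{thm:density}). This gives density for all $n\ge 2$ when
$q=2$. For $n\ge3$ and $q>2$ it determines the closure up to an index dividing
$q-1$, which we do not compute.

The approximation rests on two observations. First, twisting maps can be cut
off along tubes around conics. Second, two conics may meet in one rational point
and one Galois orbit of length three, so that the commutator of two cut-off
twists has small support. The obstruction comes from an extension of $\delta$ to
the whole group $\Bir(X)$ of a surface, combined with a theorem of Lamy and
Schneider~\cite{LS}.

Section~2 is preparatory. We fix the topology, define $\delta$ by means of
Serre's invariant~\cite{Serre}, and approximate its kernel by products of
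three-cycles. The arguments there are of the kind used for Higman--Thompson
groups~\cite{Higman} and topological full groups~\cite{Nek}.

In Section~3 we show that all three-cycles are limits of birational permutations
of $\PP^n$.

In Section~4 we turn to surfaces, study the effect of a blow-up on $\delta$, and
determine the closure for the plane.

\section{Diffeomorphisms and Serre's invariant}

Let $K$ be a finite extension of $\QQ_p$, with ring of integers $\oo$,
uniformizer $\pi$ and residue field $k=\FF_q$. Let $\chi:K^*\to k^*$ be the
homomorphism which sends $\pi$ to $1$ and a unit to its residue class. A
\emph{manifold} is a compact $K$-analytic manifold of pure dimension $n$, and all
diffeomorphisms are analytic. Throughout the paper $n\ge2$ and $M=\PP^n(K)$.

A \emph{ball} of $K^m$ is a set $B=a+\pi^j\oo^m$ with $j\ge0$; its radius is
$\rad B=|\pi|^j$. A function $\varphi$ is \emph{rigid} on $B$ if
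$\varphi(a+\pi^jx)$ is a power series in $x$ whose coefficients tend to zero. The
largest absolute value of a coefficient is the Gauss norm $|\varphi|_B$. An
analytic function on a compact open set $\Omega\subset K^m$ is a finite sum
$\sum\one_{B_i}\varphi_i$ with $\varphi_i$ rigid on $B_i\subset\Omega$. We put
$$
\|\varphi\|_r=\inf\ \max_i\ (\rad B_i)^{-r}\,|\varphi_i|_{B_i}\qquad(r\ge0),
$$
where the infimum is over all such expressions. These norms are ultrametric and
submultiplicative, and they increase with $r$. For vector-valued functions we
take the maximum over the components.

\emph{Convergence} will mean convergence for every $\|\cdot\|_r$. It follows from
convergence in Gauss norm on the balls of a fixed partition. It implies the
uniform convergence of all derivatives and all iterated difference quotients,
since for the finite differences of $\varphi$, extended by zero, one has
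$$
|\Delta_{h_1}\cdots\Delta_{h_r}\varphi|\le\|\varphi\|_r\,|h_1|\cdots|h_r|.
$$

\begin{lemma}\label{lem:analysis}
Let $\varphi$ be analytic on $\Omega$, and let $g:\Omega'\to\Omega$ be an
analytic map of compact open sets.
\begin{enumerate}
\item We have $\|\varphi\circ g\|_r\le C\|\varphi\|_r$, with $C$ depending only
on $g$ and $r$.
\item If $g_i\to g$, then $\varphi\circ g_i\to\varphi\circ g$.
\item If $\varphi$ vanishes to order greater than $r$ at $a$, then
$\|\one_B\varphi\|_r\to0$ as the ball $B$ shrinks to $a$.
\item If $|\varphi|<1$ on $\Omega$, then $\varphi^{p^i}\to0$ and
$(1+\varphi)^{p^i}\to1$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is a power $c\le1$ of $|\pi|$ with the following property: for every radius
$\rho$ and every $a\in\Omega'$, the map $g$ is rigid on the ball $B'$ of radius
$c\rho$ about $a$, and $|g-g(a)|_{B'}\le\rho$. The preimage of a ball of radius
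$\rho$ is a disjoint union of such balls $B'$. This gives (1) with $C=c^{-r}$.

For (2), partition $\Omega$ into balls of a radius $\rho$ on which $\varphi$ is
rigid, and put $\varphi_\alpha=\partial^\alpha\varphi/\alpha!$. By (1) we have
$\|\varphi_\alpha\circ g\|_r\le C'\rho^{-|\alpha|}$ with $C'$ independent of
$\alpha$. If $\|u\|_r<\rho$, the series
$$
\varphi\circ(g+u)-\varphi\circ g=\sum_{\alpha\ne0}(\varphi_\alpha\circ g)\,u^\alpha
$$
converges in Gauss norm on a sufficiently fine partition. Its sum therefore has
norm at most $C'\|u\|_r/\rho$.

In (3) we have $|\varphi|_B=O((\rad B)^{r+1})$. For (4), choose a partition into
balls with $|\varphi|_B<1$. Both limits then hold in Gauss norm.
\end{proof}

We identify $M$, which is a disjoint union of $n+1$ copies of $\oo^n$, with a
compact open subset of $K^n$. By the lemma, the resulting topology on $\Diff(M)$
is independent of this identification, and composition is continuous in each
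variable separately. In particular, the closure of a subgroup is stable under
composition. We shall often use two elementary facts. A germ tangent to the
identity at $a$ maps every small ball about $a$ onto itself. Any cover of a
compact open set by balls contained in it has a finite disjoint subcover.

Serre~\cite{Serre} proved that a manifold $Y$ is a disjoint union of finitely
many copies of $\oo^n$, and that their number $\nu(Y)$ is well defined modulo
$q-1$. For an analytic function $\varphi:Y\to K^*$ we put
$$
I_Y(\varphi)=\prod_{c\in k^*}c^{\,\nu(\{\chi\circ\varphi=c\})}\in k^*.
$$
If $Y$ is cut into copies of $\oo^n$ on which $\chi\circ\varphi$ is constant,
then $I_Y(\varphi)$ is the product of these constants. Hence $I_Y$ is
multiplicative in $\varphi$.

A \emph{volume form} is a nowhere vanishing analytic $n$-form. For nonempty $Y$,
let $T(Y)$ be the set of volume forms, where $\omega$ and $\varphi\omega$ are
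identified if $I_Y(\varphi)=1$. This is a torsor under $k^*$, with
$[\varphi\omega]=I_Y(\varphi)[\omega]$.

\begin{definition}
For $f\in\Diff(Y)$, let $\delta(f)=I_Y(f^*\omega/\omega)$ be the element of $k^*$
by which $f^*$ acts on $T(Y)$.
\end{definition}

The map $\delta$ is a homomorphism. It is locally constant, already for uniform
convergence of maps and their first derivatives. It is also surjective: for
$u\in\oo^*$, the map
$$
d_u(x)=(ux_1,x_2,\dots,x_n)
$$
on one copy of $\oo^n$, extended by the identity, has image $\chi(u)$.

Let $U\subset M$ be compact open, and let $\gamma_1,\gamma_2,\gamma_3:U\to M$ be
analytic open embeddings with disjoint images. The \emph{three-cycle}
$c(U;\gamma_1,\gamma_2,\gamma_3)$ acts by
$\gamma_1x\mapsto\gamma_2x\mapsto\gamma_3x\mapsto\gamma_1x$ for $x\in U$, and
fixes all other points. The three-cycles generate a normal subgroup $\cA$ of
$\Diff(M)$. Put $\Gamma=\Diff(M)/\cA$.

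Given a manifold $Y$ and $f\in\Diff(Y)$, choose an open embedding $\iota:Y\to M$
which is not onto. Let $\cl f\in\Gamma$ be the class of $\iota f\iota^{-1}$,
extended by the identity.

\begin{lemma}\label{lem:classes}
The class $\cl f$ is independent of $\iota$. The group $\Gamma$ is abelian, and
for $Y=M$ the class $\cl f$ is the image of $f$ in $\Gamma$. Moreover:
\begin{enumerate}
\item an involution exchanging two copies of $\oo^n$ has trivial class;
\item a translation of $\oo^n$ has trivial class, and $\cl{d_u}$ depends only on
$\chi(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If two embeddings have disjoint images which do not cover $M$, the resulting maps
are conjugate by a three-cycle. Any two non-surjective embeddings are joined by a
chain of such pairs, through embeddings with small image. So $\cl f$ is well
defined. It is central, since conjugation only changes $\iota$.

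If $f\in\Diff(M)$ is not the identity, choose a small ball $U$ disjoint from
$f(U)$, and let $t$ be the involution exchanging $U$ and $f(U)$ by means of $f$.
Both $t$ and $tf$ are the identity on some ball. Hence maps with this last
property generate $\Diff(M)$. For such a map $f$, the image in $\Gamma$ is
$\cl f$. This proves the first assertions.

The involutions in (1) are conjugate to one another, so they have a common class
$\sigma$, with $\sigma^2=1$. If $q$ is even, cutting each copy into $q$ pieces
gives $\sigma=\sigma^q=1$. If $q$ is odd, let $u\in\oo^*$ have order $q-1$. On
$\pi\oo\times\oo^{n-1}$ the map $d_u$ is conjugate to $d_u$ on $\oo^n$. On the
complement it is a cyclic permutation, of order $q-1$, of $q-1$ copies of
$\oo^n$. Thus $\cl{d_u}=\cl{d_u}\sigma^{q-2}$, and again $\sigma=1$.

Finally let $f\in\Diff(\oo)$. Cutting along the second coordinate shows that
$f\times\id$ on $\oo^n$ is a disjoint union of $q$ copies of itself. Hence
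$\cl{f\times\id}^{q-1}=1$. The groups $\oo$ and $1+\pi\oo$ are $(q-1)$-divisible,
and (2) follows.
\end{proof}

\begin{lemma}\label{lem:affine}
If $f\in\Diff(M)$ is locally affine in $K^n$ and $\delta(f)=1$, then $f\in\cA$.
\end{lemma}

\begin{proof}
Call a bijection between compact open subsets of $K^n$ \emph{elementary} if it is
locally of the form $x\mapsto(\pi^ax_1,x_2,\dots,x_n)+b$. If $a=0$ everywhere,
call it a \emph{piecewise translation}. Two compact open sets of the same Haar
volume are related by a piecewise translation.

We first show that $\cl e=1$ for every elementary self-map $e$ of a set $Y$. A
piecewise translation permutes the balls of some small radius, so this case
follows from Lemma~\ref{lem:classes}.

In general, let $Y_a$ be the locus where the exponent is $a$. After conjugation
by a piecewise translation, we have $Y_a=Z_a\times\oo^{n-1}$ with disjoint sets
$Z_a\subset K$. Their union $Z$ has volume $\sum q^{-a}\vol Z_a$. So there is a
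bijection $e_1$ of $Z$ which is locally of the form $x\mapsto\pi^ax+b$ on $Z_a$.
The maps $e$ and $e_1\times\id$ differ by a piecewise translation, and it remains
to treat $e_1\times\id$.

The map $e_1$ sends the $m$ discs of one partition of $Z$ affinely onto those of
another. By Lemma~\ref{lem:classes}, we are free to compose it with elementary
exchanges and with translations of the discs of the second partition. If $m$ is
the number of maximal discs of $Z$, these operations reduce $e_1$ to the
identity. Otherwise each partition contains $q$ discs which make up a larger
disc, as one sees by considering a smallest member which is not maximal in $Z$.
We can then arrange that $e_1$ maps one of these larger discs onto the other by a
single formula $\pi^ax+b$. This lowers $m$, and $\cl e=1$ follows by induction.

Now let $A\in\GL_n(K)$ and let $U\subset K^n$ be compact open. Choose an
elementary bijection $e:AU\to U$, and put $\kappa(A,U)=\cl{eA|_U}$. By the above
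this is independent of $e$, and
$$
\kappa(AA',U)=\kappa(A,A'U)\,\kappa(A',U).
$$
It depends on $U$ only through $\vol U$, because $A$ conjugates piecewise
translations into piecewise translations. Therefore $\kappa(\cdot,U)$ is a
homomorphism on the group of matrices with unit determinant. It is trivial on the
perfect group $\SL_n(K)$. Writing
$A=\mathrm{diag}(\pi^a,1,\dots,1)\,d_uA_0$ with $A_0\in\SL_n(K)$, we find that
$\kappa(A,B)=\cl{d_u}$ for every ball $B$.

Partition $M$ into balls $B_i$ on which $f$ is affine, with linear part $A_i$.
Elementary bijections $f(B_i)\to B_i$ assemble into an elementary self-map $e$ of
$M$. Hence
$$
\cl f=\cl{ef}=\prod_i\kappa(A_i,B_i)=\cl{d_u},
$$
where $\chi(u)=\prod\chi(\det A_i)=\delta(f)=1$. So $\cl f=1$.
\end{proof}

\begin{proposition}\label{prop:kernel}
Every $f\in\Diff(M)$ with $\delta(f)=1$ lies in the closure of $\cA$.
\end{proposition}

\begin{proof}
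Fix $r\ge1$ and $\varepsilon>0$. For $a\in M$, let $\ell$ be the affine map
tangent to $f$ at $a$, and let $\lambda$ be the homothety of centre $a$ and ratio
$1+p$. We have $(1+p)^m\ne1+p$ for $m\ge2$, so the germ $\lambda\ell^{-1}f$ can
be linearized degree by degree. Thus there is a polynomial map $h$, tangent to
the identity at $a$, such that $f$ and $\ell\circ\lambda^{-1}h^{-1}\lambda h$ have
the same $r$-jet at $a$.

A small ball $B$ about $a$ is preserved by $\lambda$ and $h$, and satisfies
$f(B)=\ell(B)$. By Lemma~\ref{lem:analysis}(3), we may also assume that the two
maps differ on $B$ by at most $\varepsilon$ in the norm $\|\cdot\|_r$.

Partitioning $M$ into such balls, we obtain $f'\in\Diff(M)$ with
$\|f-f'\|_r\le\varepsilon$, which is the product of a locally affine
diffeomorphism $f''$ and a commutator. For small $\varepsilon$ we have
$\delta(f'')=\delta(f')=1$. Lemmas~\ref{lem:classes} and~\ref{lem:affine} now
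give $f'\in\cA$.
\end{proof}

\section{Birational permutations of projective space}

Let $G=\Bireg(\PP^n_K)$, and let $\overline G$ be its closure in $\Diff(M)$. The
set $H=\overline G\cap\overline G^{\,-1}$ is a group containing $\PGL_{n+1}(K)$.

Fix a nonsquare $d=\theta^2$ of $K$, and put $z=x_1+\theta x_2$ and
$N=z\bar z=x_1^2-dx_2^2$. To obtain formulas valid at all rational points, we
place their poles on a Galois orbit of divisors without rational points. This
device is used for addition laws in \cite[Theorem~3.1]{AKR}. Choose an extension
$K(\alpha)$ of degree $n$, and put
$$
F=\mathrm{Norm}_{K(\alpha)/K}
\bigl(x_0^2+\alpha N+\alpha^2x_3^2+\dots+\alpha^{n-1}x_n^2\bigr).
$$
This form has degree $2n$ and no zero on $M$. Define
$$
\Psi=(\psi_1,\dots,\psi_n)
=\frac1F\bigl(x_0^{2n},\,x_0^{2n-2}N,\,x_0^{2n-1}x_3,\dots,x_0^{2n-1}x_n\bigr),
\qquad \zeta=\frac{x_0^{2n-1}z}{F},
$$
so that $\zeta\bar\zeta=\psi_1\psi_2$. Let $R$ be the ring of quotients of
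polynomials in $\psi_1,\dots,\psi_n$ whose denominator has no zero on $M$. A
\emph{tube} is the preimage in $M$ of a ball of $K^n$ under $\Psi$.

Let $M^\circ\subset M$ be the set where $x_0\ne0$ and $z\ne0$. On this set,
$\Psi$ and $(N/x_0^2,x_3/x_0,\dots,x_n/x_0)$ are analytic functions of each
other. So for $y\in M^\circ$, the fibre of $\Psi:M\to K^n$ through $y$ is the set
of rational points of a smooth plane conic $C_y$, and the kernel of $d\Psi$ at
$y$ is the tangent line of $C_y$.

Let $\varphi:M\to K$ be analytic and constant on the fibres of $\Psi$. Consider
the map which leaves $x_0,x_3,\dots,x_n$ unchanged and acts by
\begin{equation}\label{eq:twist}
z\longmapsto z\,\frac{1+\bar u}{1+u}.
\end{equation}
We denote it by $\tau_\varphi$ when $u=\theta\varphi$, and by $\mu_\varphi$ when
$u=\zeta\varphi$. In the second case we require that
$u\bar u=\psi_1\psi_2\varphi^2$ omit the value $1$ on $M$. In both cases $1+u$
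has no zero on $M$, and the map preserves $N$ and $\Psi$.

The inverse is obtained by changing $\varphi$ to $-\varphi$. This is clear for
$\tau_\varphi$. For $\mu_\varphi$ it holds because the new value $u'$ of $u$
satisfies $1-u'=(1-u\bar u)/(1+u)$. In particular both maps lie in $G$ when
$\varphi\in R$. We call the maps $\tau_t$, with $t\in K^*$ constant,
\emph{rotations}. They have no fixed point in $M^\circ$.

\begin{lemma}\label{lem:cutoff}
Let $W$ be a tube and $\varphi\in R$. Then $\tau_{\varphi\one_W}\in H$. If
$\psi_1\psi_2\varphi^2$ omits the value $1$ on $W$, then also
$\mu_{\varphi\one_W}\in H$.
\end{lemma}

\begin{proof}
Write $W=\Psi^{-1}(c+\pi^j\oo^n)$. The function
$$
e=\prod_{l=1}^n\bigl(1+\pi^{1-2j}(\psi_l-c_l)^2\bigr)^{-1}
$$
lies in $R$. It satisfies $|e-1|<1$ on $W$ and $|e|<1$ off $W$. By
Lemma~\ref{lem:analysis}(4), the elements $\varphi_i=\varphi e^{p^i}$ of $R$ tend
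to $\varphi\one_W$. Under the second hypothesis, $\psi_1\psi_2\varphi_i^2$ omits
the value $1$ for large $i$, by compactness.

Formula~\eqref{eq:twist} is analytic in the point and in the value of $\varphi$,
on a compact open neighbourhood of the graph of $\varphi\one_W$. So the maps
attached to $\varphi_i$ converge, by Lemma~\ref{lem:analysis}(2). The same
argument with $-\varphi$ treats the inverses.
\end{proof}

Let $\cT\subset H$ be the group generated by the maps of
Lemma~\ref{lem:cutoff}. It preserves $\Psi$ and $M^\circ$. It contains the
rotations, since $M$ is a finite disjoint union of tubes. For $a\in\cT$ and a
tube $W$, let $a_W$ be equal to $a$ on $W$ and to the identity elsewhere. Then
$a_W\in\cT$, because $a\mapsto a_W$ is multiplicative and two tubes are nested or
disjoint.

In what follows, a \emph{germ} at $y$ is a germ of a local diffeomorphism of $M$,
and its \emph{target} is the image of $y$.

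\begin{definition}
A triple $(\gamma_1,\gamma_2,\gamma_3)$ of germs at $y$ with distinct targets is
\emph{admissible} if $c(U;\gamma_1,\gamma_2,\gamma_3)\in H$ for all compact open
subsets $U$ of some neighbourhood of $y$. A germ $\gamma$ at $y$ is \emph{good}
if there are germs $\eta$, with infinitely many different targets, for which
$(\id,\gamma,\eta)$ is admissible.
\end{definition}

\begin{lemma}\label{lem:good}
If $a\in\cT$ moves the point $y\in M^\circ$, then the germ of $a$ at $y$ is good.
\end{lemma}

\begin{proof}
Choose a closed point of degree three on $C=C_y\cong\PP^1$. In the plane of $C$,
let $C'\ne C$ be a smooth conic over $K$ through this point and through $y$. By
B\'ezout's theorem, the two conics are transverse at $y$ and have no other common
rational point. Since both have a rational point, we have $C'=hC$ for some
$h\in\PGL_{n+1}(K)$. The map
$$
\Phi=(\Psi,\Psi\circ h^{-1}):M\to K^n\times K^n
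$$
is then an immersion at $y$, and $y$ is the only point of its fibre.

Let $s$ be a rotation and put $b=hsh^{-1}$. Since $M$ is compact, the preimage
$V$ of a small product of balls about $\Phi(y)$ is an arbitrarily small
neighbourhood of $y$. Choose it so that $\Phi$ is injective on $V$, and so that
$aV$ and $bV$ are disjoint from $V$. Every compact open subset of $V$ is then a
finite disjoint union of sets $U=W\cap hW'$, with $W$ and $W'$ tubes.

For such a set $U$, consider the elements $a'=a_W$ and $b'=hs_{W'}h^{-1}$ of $H$.
The set $aU\subset W\setminus U$ misses $hW'$, and $bU\subset hW'\setminus U$
misses $W$. Let $t$ be the involution exchanging $U$ and $aU$ by means of $a$. It
agrees with $a'$ on $hW'$, so that $a'b'a'^{-1}=tb't$. The map $b'tb'^{-1}$
exchanges $bx$ and $ax$ for $x\in U$. It follows that
$$
a'b'a'^{-1}b'^{-1}=t\cdot b'tb'^{-1}=c(U;\id,a,b).
$$
Thus $(\id,a,b)$ is admissible at $y$. As $s$ varies, $b(y)$ takes infinitely
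many values.
\end{proof}

Let $\cP$ be the set of all finite composites of good germs. It is stable under
conjugation by $\PGL_{n+1}(K)$. It contains the germ of every $a\in\cT$ at every
$y\in M^\circ$: if $a(y)=y$, write $a=(as^{-1})s$ with $s$ a rotation.

\begin{lemma}\label{lem:admissible}
The set $\cP$ is stable under inversion. If $\gamma,\eta\in\cP$ are germs at $y$
and the points $y$, $\gamma y$, $\eta y$ are distinct, then $(\id,\gamma,\eta)$
is admissible.
\end{lemma}

\begin{proof}
Admissibility is preserved when we permute a triple, or compose its members on
the right with one germ. Two overlapping three-cycles of a finite set generate
the alternating group on the union of their supports. So if two admissible
triples overlap, and the germs in their union have distinct targets, then every
triple taken from that union is admissible. We deduce three facts.

(a) If $\gamma$ and $\eta$ are good germs at $y$ with distinct targets, then
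$(\id,\gamma,\eta)$ is admissible. Indeed, we can choose admissible triples
$(\id,\gamma,\gamma')$ and $(\id,\eta,\eta')$ with five distinct targets in all.

(b) The inverse of a good germ is good. Indeed, if $(\id,\gamma,\eta)$ is
admissible, then so is $(\gamma^{-1},\id,\eta\gamma^{-1})$.

(c) If $\gamma$ and $\gamma'$ are good and $\gamma'\gamma$ does not fix its
source, then $\gamma'\gamma$ is good. Indeed, $(\id,\gamma^{-1},\gamma')$ is
admissible by (a) and (b), and $(\id,\gamma',\eta)$ is admissible for germs
$\eta$ with infinitely many targets. For all but finitely many of these targets,
$(\gamma^{-1},\gamma',\eta)$ is therefore admissible, and so is
$(\id,\gamma'\gamma,\eta\gamma)$.

Now let $\gamma=\gamma_m\cdots\gamma_1$ be a composite of good germs, with source
$y$ and $\gamma y\ne y$. Conjugates of rotations provide good germs at $y$ with
infinitely many targets. Choose one of them, $\xi$, whose target differs from all
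the points $\gamma_i\cdots\gamma_1y$. By (b), (c) and induction, each
$\gamma_i\cdots\gamma_1\xi^{-1}$ is good. Hence $\gamma=(\gamma\xi^{-1})\xi$ is
good. The lemma now follows from (a) and (b).
\end{proof}

The next proof uses the decomposition of homogeneous vector fields into shears
and overshears, familiar from the work of Anders\'en and Lempert~\cite{AL}.

\begin{lemma}\label{lem:jets}
For every $r\ge1$, each germ has the same $r$-jet as some germ in $\cP$.
\end{lemma}

\begin{proof}
The group $\PGL_{n+1}(K)$ is doubly transitive on $M$, so any two points are
joined by a germ in $\cP$. It is therefore enough to consider germs fixing
$y=(1:1:0:\dots:0)$. Those in $\cP$ form a group $\cP_y$. We set $x_0=1$ and use
the coordinates $X=(x_1-1,x_2,\dots,x_n)$. The group $\GL_n(K)$, acting linearly
on $X$, normalizes $\cP_y$.

Take $\varphi=t/\psi_1(y)$ with $t\in K$ and $t^2\ne1$, and cut $\mu_\varphi$ off
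along a thin tube about $C_y$. The resulting map fixes the hyperplane $X_2=0$
pointwise, and acts on $C_y$ by $z\mapsto(z+t)/(1+tz)$. Its differential at $y$
is
$$
\mathrm{diag}\Bigl(1,\frac{1-t}{1+t},1,\dots,1\Bigr).
$$
These matrices generate $\GL_n(K)$ as a normal subgroup. This settles the case
$r=1$.

For $m\ge2$, let $V_m$ be the space of homogeneous polynomial vector fields of
degree $m$. Let $E_m$ be the set of $v\in V_m$ such that $X+v$ is the $m$-jet of
an element of $\cP_y$. It is an additive subgroup, stable under $\GL_n(K)$.

The function $\psi_2-\psi_1$ vanishes on $C_y$, and its linear term at $y$ is a
nonzero multiple of $X_1$. Formula~\eqref{eq:twist} changes $z$ by
$z(\bar u-u)/(1+u)$. Consider, on thin tubes, the maps $\tau_\varphi$ with
$\varphi=t(\psi_2-\psi_1)^m$ and the maps $\mu_\varphi$ with
$\varphi=t(\psi_2-\psi_1)^{m-1}$, for $t\in K$. Their leading terms show that
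$E_m$ contains the two lines
$$
K\,X_1^m\,\partial_2\qquad\text{and}\qquad K\,X_1^{m-1}X_2\,\partial_2 .
$$
Hence $E_m$ contains the subrepresentation which these lines generate.

By Pieri's rule in characteristic zero, $V_m$ is the sum of two irreducible
representations of $\GL_n(K)$, one of which is the kernel of the divergence. The
first line lies in this kernel and the second does not. Thus $E_m=V_m$, and the
lemma follows by induction on $r$.
\end{proof}

\begin{theorem}\label{thm:density}
Let $n\ge2$. Every diffeomorphism $f$ of $\PP^n(K)$ with $\delta(f)=1$ is a limit
of birational permutations. Consequently $\overline G=\delta^{-1}(\delta(G))$ is
an open normal subgroup of $\Diff(\PP^n(K))$, of index dividing $q-1$. In
particular, birational permutations are dense when $q=2$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:kernel}, the first assertion follows once we show that
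every three-cycle $c=c(U;\id,\gamma,\eta)$ lies in $\overline G$. Fix $r\ge1$ and
$\varepsilon>0$.

For $y\in U$, Lemma~\ref{lem:jets} gives germs $\gamma',\eta'\in\cP$ with the same
$r$-jets at $y$ as $\gamma,\eta$. If $B$ is a small ball about $y$, then
$\gamma'B=\gamma B$ and $\eta'B=\eta B$. Moreover
$c(B;\id,\gamma',\eta')\in H$, by Lemma~\ref{lem:admissible}. The difference
$$
c(B;\id,\gamma,\eta)-c(B;\id,\gamma',\eta')
$$
is a sum of three terms $(\one_B\varphi_\iota)\circ\iota^{-1}$, for
$\iota\in\{\id,\gamma,\eta\}$. Here $\varphi_\iota$ is independent of $B$ and
vanishes to order greater than $r$ at $y$. By parts (1) and (3) of
Lemma~\ref{lem:analysis}, the difference has norm at most $\varepsilon$ for small
$B$.

Partition $U$ into finitely many such balls. The corresponding three-cycles in
$H$ have disjoint supports, and their product $c'$ satisfies
$\|c-c'\|_r\le\varepsilon$. So $c\in\overline G$.

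It follows that $\overline G$ contains $G\cdot\ker\delta=\delta^{-1}(\delta(G))$.
This subgroup is closed, because $\delta$ is locally constant.
\end{proof}

\begin{remark}
The closure of $G$ is the same for every topology between ours and that of
uniform convergence of maps and their first derivatives, since $\delta$ is
locally constant for all of them. On the other hand, $\delta(f)$ can be changed at
will by altering $f$ on an arbitrarily small ball. So every diffeomorphism of
$\PP^n(K)$ is a \emph{uniform} limit of birational permutations.
\end{remark}

\section{The case of surfaces}

It remains to compute the group $\delta(G)$, which we do for $n=2$. In this
section a \emph{surface} is smooth, projective and geometrically integral over
$K$, and has a rational point. We write $T(X)$ for $T(X(K))$.

\subsection{Blowing up}

Let $\beta:\widetilde X\to X$ be the blow-up of a closed point $P$. We attach to
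it an isomorphism of torsors $\beta_T:T(X)\to T(\widetilde X)$. If $P$ is not
rational, then $\beta$ induces a diffeomorphism on rational points, and we put
$\beta_T=\beta^*$.

Suppose that $P$ is rational. Choose analytic coordinates $(x,y)$ centred at $P$,
and a small ball $B=\pi^j\oo^2$ in these coordinates. Its preimage in
$\widetilde X(K)$ is the disjoint union of two copies of $\oo^2$, namely
$$
B_1=\{(x,\,y/x)\in\pi^j\oo\times\oo\},\qquad
B_2=\{(x/y,\,y)\in\pi\oo\times\pi^j\oo\}.
$$
Let $w$ be the function equal to $x$ on $B_1$, to $y$ on $B_2$, and to $1$
elsewhere. If $\omega$ is a volume form on $X(K)$, then $\beta^*\omega/w$ is a
volume form on $\widetilde X(K)$. Write $\omega=a\,dx\wedge dy$ at the point $P$,
and put
$$
\beta_T[\omega]=\chi(a)^{-1}\,[\beta^*\omega/w].
$$
One small ball has been replaced by two, so that
$$
I_{\widetilde X(K)}(\varphi\circ\beta)=I_{X(K)}(\varphi)\,\chi(\varphi(P)).
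$$
Hence $\beta_T$ is well defined on classes and commutes with the action of $k^*$.

\begin{lemma}\label{lem:blowup}
The isomorphism $\beta_T$ depends neither on the ball nor on the coordinates.
\end{lemma}

\begin{proof}
We write $I$ for $I_{\widetilde X(K)}$, and use the identity
$\prod_{c\in k^*}c=-1$.

Replacing $j$ by $j+1$ divides $w$ by $x$ on $\pi^j\oo^*\times\pi^j\oo$, and by
$y$ on $\pi^{j+1}\oo\times\pi^j\oo^*$. Each of these two sets contributes a factor
$-1$ to $I$. So the ball is irrelevant.

Let $(x',y')$ be other coordinates, with Jacobian matrix $A$ at $P$ and associated
function $w'$. We have to prove that
\begin{equation}\label{eq:coordinates}
I(w'/w)=\chi(\det A).
\end{equation}
If $A$ is the identity and $j$ is large, then the sets $B_1$ and $B_2$ are the
same in both systems, and $w'/w\equiv1\pmod\pi$. So \eqref{eq:coordinates} holds
in this case, and we are reduced to linear changes of coordinates.

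For these, the left side can be computed on the blow-up of $K^2$ at the origin,
with $j=0$. It is a homomorphism $\GL_2(K)\to k^*$, and hence factors through the
determinant. Two cases are therefore enough.

If $(x',y')=(ux,y)$ with $u\in\oo^*$, then $w'/w$ equals $u$ on $B_1$ and $1$
elsewhere. This gives \eqref{eq:coordinates}.

If $(x',y')=(x,y/\pi)$, the two balls are $\oo^2$ and $\oo\times\pi\oo$. Put
$t=y/x$, with values in $\PP^1(K)$. The contributions to $I(w'/w)$ are as follows.
$$
\begin{array}{l|c|c}
\text{region}&w'/w&\text{contribution}\\ \hline
y\in\oo^*,\ x\in\oo^*&1/x&(-1)^{q-1}=1\\
y\in\oo^*,\ x\in\pi\oo&1/y&-1\\
y\in\pi\oo,\ |t|<1&1&1\\
y\in\pi\oo,\ |t|=1&t/\pi&-1\\
y\in\pi\oo,\ |t|>1&1/\pi&1
\end{array}
$$
Their product is $1=\chi(\pi^{-1})$, as required.
\end{proof}

\begin{proposition}\label{prop:extension}
For every surface $X$, the homomorphism $\delta:\Bireg(X)\to k^*$ extends to a
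homomorphism $\Bir(X)\to k^*$.
\end{proposition}

\begin{proof}
A birational morphism $f:Z\to X$ of surfaces is, up to isomorphism, a composite of
blow-ups of closed points. Composing the maps $\beta_T$ gives an isomorphism
$f_T:T(X)\to T(Z)$.

Two factorizations of $f$ blow up the same proper and infinitely near points. They
differ by successive interchanges of two consecutive blow-ups with disjoint
centres. The maps attached to two such blow-ups commute, since by
Lemma~\ref{lem:blowup} we may use disjoint balls. That lemma also shows that the
construction is compatible with isomorphisms. Hence $f_T$ is well defined, and
$(ff')_T=f'_Tf_T$.

Write $g\in\Bir(X)$ as $f_2f_1^{-1}$, with birational morphisms
$f_1,f_2:Z\to X$. The automorphism $(f_1)_T^{-1}(f_2)_T$ of $T(X)$ is
multiplication by an element of $k^*$. Any two models are dominated by a third,
so this element is independent of $Z$ and multiplicative in $g$.

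Suppose that $g\in\Bireg(X)$. Then $g$ restricts to an isomorphism $U\to U'$
between Zariski open sets containing $X(K)$. We can choose $Z$ so that $f_1$ is an
isomorphism over $U$, and then $f_2$ is an isomorphism over $U'$. No rational
point is blown up on either side. The automorphism of $T(X)$ is therefore $g^*$,
which is multiplication by $\delta(g)$.
\end{proof}

Lamy and Schneider~\cite{LS} proved that, over any perfect field, the group
$\Bir(\PP^2)$ is generated by involutions. This yields the reciprocity law.

\begin{theorem}\label{thm:reciprocity}
Let $X$ be a $K$-rational surface. Then $\delta(g)=\pm1$ for every
$g\in\Bireg(X)$. In particular, if $q\ge4$, then $\Bireg(X)$ is not dense in
$\Diff(X(K))$, even for uniform convergence of maps and their first derivatives.
\end{theorem}

\begin{proof}
The group $\Bir(X)\cong\Bir(\PP^2_K)$ is generated by involutions. So its image
under the homomorphism of Proposition~\ref{prop:extension} lies in $\{\pm1\}$. On
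$\Diff(X(K))$, the map $\delta$ is surjective and locally constant.
\end{proof}

\subsection{The projective plane}

\begin{lemma}\label{lem:geiser}
There is a birational permutation $g$ of $\PP^2_K$ with $\delta(g)=-1$.
\end{lemma}

\begin{proof}
Let $E/K$ be an extension of degree seven. The tuples of conjugates of the points
of $\PP^2(E)$ are Zariski dense in $(\PP^2)^7$. So there is a closed point of
degree seven in general position. Its blow-up $X$ is a del Pezzo surface of degree
two, and $X\to\PP^2$ is an isomorphism over a neighbourhood of $\PP^2(K)$. The
Geiser involution of $X$ therefore defines a birational permutation $g$ of
$\PP^2$.

The fixed locus on $X$ is the smooth ramification curve of the anticanonical double
cover. So the differential of $g$ has determinant $-1$ at each fixed point. If
$\omega$ is a volume form, it follows that $\omega-g^*\omega$ has no zero on some
invariant compact open neighbourhood $V$ of the fixed set in $X(K)$. The
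involution acts freely outside $V$, so the complement of $V$ has the form
$Y\sqcup gY$ with $Y$ compact open.

Define $\omega'$ to be $\omega-g^*\omega$ on $V$, to be $\omega$ on $Y$, and to be
$-g^*\omega$ on $gY$. This is a volume form with $g^*\omega'=-\omega'$. Since
$\PP^2(K)$ is a union of three disjoint copies of $\oo^2$, we get
$\delta(g)=(-1)^3=-1$.
\end{proof}

\begin{theorem}\label{thm:plane}
Let $K$ be a finite extension of $\QQ_p$ with residue field $\FF_q$. An analytic
diffeomorphism $f$ of $\PP^2(K)$ is a limit of birational permutations if and only
if $\delta(f)=\pm1$. The closure of $\Bireg(\PP^2_K)$ has index
$(q-1)/\gcd(2,q-1)$ in $\Diff(\PP^2(K))$. In particular, birational permutations
are dense if and only if $q\le3$.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:reciprocity} and Lemma~\ref{lem:geiser} give
$\delta(G)=\{\pm1\}$. The result follows from Theorem~\ref{thm:density} and the
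surjectivity of $\delta$.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{thm:reciprocity} uses dimension two twice: the centres
of blow-ups are points, and the Cremona group is generated by involutions. We do
not know whether $\delta(g)=\pm1$ for all birational permutations of $\PP^n$ when
$n\ge3$. By Theorem~\ref{thm:density}, the subgroup $\delta(G)$ of $\FF_q^*$ is
all that remains to be found in that case.
\end{remark}

\end{document}
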